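# The second Brauer–Thrall conjecture for Cohen–Macaulay singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a complete Cohen–Macaulay local ring whose residue field $k$ is uncountable, algebraically closed, and of characteristic zero. We prove that the indecomposable maximal Cohen–Macaulay $R$-modules either are countable in number and bounded in multiplicity, or occur in families of cardinality $|k|$ in infinitely many multiplicities. We list the rings of the first kind in every dimension. The singularity need not be isolated. If it is, then countable representation type implies finite representation type.

## Introduction

The supply of maximal Cohen–Macaulay (MCM) modules over a local ring is a sensitive measure of its singularity. By work of Buchweitz, Greuel, and Schreyer [3] and Knörrer [14], the complex hypersurface singularities with finitely many indecomposable MCM modules are the simple ones. Allowing countably many adds only $A_\infty$ and $D_\infty$. Christensen, Piepmeyer, Striuli, and Takahashi [5] reached the simple singularities with no Gorenstein hypothesis by counting totally reflexive modules. Here we count all MCM modules, over rings that need be neither Gorenstein nor isolated singularities.

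A local ring has *finite* or *countable* CM type if its indecomposable MCM modules form a finite or countable set of isomorphism classes. It has *bounded* CM type if their multiplicities are bounded. Three problems concern these notions.

- The second Brauer–Thrall conjecture [15, Conj. 1.5] predicts that a ring of unbounded CM type with infinite residue field has infinitely many indecomposable MCM modules in each of infinitely many multiplicities.
- Schreyer [19] asked which rings have countable CM type.
- Huneke and Leuschke [12] asked whether an isolated singularity of countable CM type has finite CM type; see [11] for a recent discussion.

The conjecture is known in dimension at most one [15, §2] and, by Dieterich [6], for isolated hypersurface singularities. For graded modules over standard graded rings there are classifications by Eisenbud and Herzog [8], Stone [21], and Faenzi and Pons-Llopis [9].

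In this introduction, $k$ is an uncountable algebraically closed field of characteristic zero, for example $\mathbb C$, and $R$ is a complete Cohen–Macaulay local $k$-algebra with residue field $k$. We solve all three problems for such rings.

**Theorem A.** *Exactly one of the following holds.*

1. *The ring $R$ has countable and bounded CM type.*
2. *For infinitely many $n$ there are $|k|$ pairwise non-isomorphic indecomposable MCM modules of multiplicity $n$.*

*If $R$ is an isolated singularity, then in the first case it has finite CM type.*

The proof goes through a classification. In dimension two it involves the chains of planes
$$P_n=k[[x_0,\dots,x_n]]/(x_ix_j : |i-j|\ge2),\qquad n\ge1.$$

**Theorem B.** *The ring $R$ has countable CM type if and only if it has bounded CM type, if and only if it is one of the following.*

- *Dimension $0$: a ring $k[[x]]/(x^n)$.*
- *Dimension $1$: a finite birational extension of a smooth or simple plane curve singularity, or one of $k[[x,y]]/(y^2)$, $k[[x,y]]/(xy^2)$, and $k[[x,y,z]]/(xy,yz,z^2)$.*
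- *Dimension $2$: the ring of invariants of a finite group of $k$-automorphisms of some $P_n$.*
- *Dimension at least $3$: a regular ring, or a hypersurface of type $A_n$, $D_n$, $E_6$, $E_7$, $E_8$, $A_\infty$, or $D_\infty$.*
- *Dimension $3$, in addition: the completed cone over the Veronese surface in $\mathbb P^5$ or over the smooth cubic scroll in $\mathbb P^4$.*

These theorems are proved in (6.3) and (6.4). The last two rings were found by Auslander and Reiten [1]. Burban and Drozd [4] discovered that chains of cyclic quotient singularities have countable CM type. The main assertion of Theorem B is that the list is complete.

For isolated singularities, an argument of Smalø turns one infinite family of modules into infinitely many; see [15, Thm. 5.3]. It relies on a Harada–Sai lemma for MCM modules, which requires the singularity to be isolated. Our substitute, proved as (2.4), uses derivations of the field $k$.

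**Theorem C.** *If the modules $M/\mathfrak m^\ell M$, with $M$ MCM and $\ell\ge1$, represent uncountably many isomorphism classes, then the second alternative in Theorem A holds.*

It remains to determine the rings to which Theorem C does not apply. In dimension at least two we show that they have minimal multiplicity. We then identify their tangent cones in dimension at least three, and use vector bundles on the punctured spectrum in dimension two.

## 1. Truncations and stable annihilators

Throughout, $k$ and $R$ are as in the introduction. We write $\mathfrak m$, $d$, $e$, and $\omega$ for the maximal ideal, dimension, multiplicity, and canonical module of $R$, and $U$ for its punctured spectrum. Modules are finitely generated. The minimal number of generators of $M$ is $\mu(M)$, and $\Omega^iM$ is its $i$th minimal syzygy.

An irreducible $k$-variety is not a union of fewer than $|k|$ proper closed subsets. In particular, an algebraic group that acts on a variety with infinitely many orbits has uncountably many.

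**(1.1) Definition.** The *truncations* of a module $M$ are the modules $M/\mathfrak m^\ell M$. In this paper, $R$ is called *discrete* if the truncations of MCM modules represent only countably many isomorphism classes.

A ring of countable CM type is discrete.

**(1.2) Stable annihilators.** Let $\mathfrak a(M)$ be the ideal of elements $a$ such that multiplication by $a$ on $M$ factors through a free module. Equivalently, $a$ annihilates $\operatorname{Ext}^1_R(M,-)$. If $\varphi$ is a presentation matrix of $M$, the condition says that
$$a\varphi=\varphi h\varphi\quad\text{for some matrix }h.$$
The module $M_{\mathfrak p}$ is free if and only if $\mathfrak a(M)\not\subseteq\mathfrak p$.

**(1.3) Lemma.** *If $R$ is discrete, then up to isomorphism only countably many MCM modules are locally free on $U$.*

**Proof.** We use Maranda's argument; cf. [22, Ch. 6]. For such a module $M$, choose a system of parameters $x_1,\dots,x_d$ in $\mathfrak a(M)$. Let $M'$ be MCM, and suppose that $M$ and $M'$ are isomorphic modulo $(x_1^2,\dots,x_d^2)$.

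The reduction of this isomorphism modulo $(x_1,\dots,x_d)$ lifts to a map $M\to M'$. Indeed, when one lifts one parameter at a time, the obstructions lie in
$$x_i\operatorname{Ext}^1_R\bigl(M,M'/(x_1^2,\dots,x_{i-1}^2)M'\bigr)=0.$$
The lift is a surjection of MCM modules with the same multiplicity with respect to the parameters, hence an isomorphism. Thus one truncation determines $M$ among MCM modules. ∎

Call $x\in\mathfrak m$ *generic* if every MCM module $M$ with $x\in\mathfrak a(M)$ satisfies $\mathfrak m\subseteq\mathfrak a(M)$. The idea of playing general elements against countably many annihilators of Ext is taken from [12, 13].

**(1.4) Lemma.** *If $R$ is discrete, then every element whose class avoids a certain countable union of proper subspaces of $\mathfrak m/\mathfrak m^2$ is generic.*

**Proof.** Let $\mathfrak a_\ell(M)$ be the ideal of those $a$ for which the equation in (1.2) is solvable modulo $\mathfrak m^\ell$. It depends only on $\ell$ and $M/\mathfrak m^\ell M$, so countably many such ideals occur. Krull's intersection theorem gives $\mathfrak a(M)=\bigcap_\ell\mathfrak a_\ell(M)$. It therefore suffices to avoid those $\mathfrak a_\ell(M)$ that are properly contained in $\mathfrak m$. Their images in $\mathfrak m/\mathfrak m^2$ are proper by Nakayama's lemma. ∎

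**(1.5)** Let $x$ be generic and let $N$ be a module with $xN=0$. Then $x$ annihilates $\operatorname{Ext}^{j+1}_R(N,-)$, so
$$\mathfrak m\subseteq\mathfrak a(\Omega^jN)\quad\text{whenever $\Omega^jN$ is MCM.}$$
Taking $N=R/\mathfrak p$ shows that $R$ is regular at every non-maximal prime $\mathfrak p$ containing $x$. If $d\ge2$, every minimal prime lies in such a prime. Hence a discrete ring of dimension at least two is reduced.

**(1.6) Lemma.** *Let $x$ be a generic non-zerodivisor, set $S=R/(x)$, and let $M$ be an MCM $R$-module. For every $y\in\mathfrak m$, multiplication by $y$ on $M/xM$ factors through a direct sum of copies of $\omega_S$.*

**Proof.** Choose an exact sequence $0\to M\to\omega^n\to L\to0$ with $L$ MCM. Its reduction modulo $x$ defines a class in
$$\operatorname{Ext}^1_S(L/xL,M/xM)\cong\operatorname{Ext}^2_R(L/xL,M).$$
By (1.5), $y$ annihilates this class. So multiplication by $y$ on $M/xM$ extends to $\omega_S^n$. ∎

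## 2. Derivations produce large modules

This section proves Theorem C. We differentiate a module with respect to its coefficients and show that the resulting self-extensions cannot all break into small pieces.

**(2.1) Fields of definition.** Present $R$ as a quotient of a power series ring. Choose a countable algebraically closed subfield $k_0\subset k$ containing the coefficients of a finite set of defining equations. Automorphisms and derivations of $k$ over $k_0$ then act on $R$ coefficientwise.

Fix $\ell$ and write $\Lambda=R/\mathfrak m^\ell=\Lambda_0\otimes_{k_0}k$. A $\Lambda$-module $N$ of dimension $r$ is given by a $k_0$-algebra map $\rho\colon\Lambda_0\to M_r(k)$. This is a $k$-point of a module variety defined over $k_0$, and isomorphism classes are $\mathrm{GL}_r$-orbits. We say that $N$ is *defined over $k_0$* if its orbit contains a $k_0$-point. There are only countably many such orbits.

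For a $k_0$-derivation $\partial$ of $k$, we call $\partial\rho$ *inner* if $\partial\rho=\rho f-f\rho$ for some $f\in M_r(k)$.

**(2.2) Lemma.** *Assume that $N$ is not defined over $k_0$. Then $N$ has $|k|$ non-isomorphic conjugates under $\operatorname{Aut}(k/k_0)$, and $\partial\rho$ is not inner for some $\partial$.*

**Proof.** Let $W$ be the smallest closed subvariety defined over $k_0$ that contains $\rho$. The conjugates of $\rho$ are the points of $W$ outside the countably many proper closed subsets defined over $k_0$. The orbit of a conjugate has no $k_0$-point, so it meets $W$ in a set that is not dense. This proves the first claim.

The tangent space of $W$ at $\rho$ consists of the vectors $\partial\rho$. Suppose they are all inner. Then the generic rank of the differential of the action map on $\mathrm{GL}_r\times W$ equals the dimension of the orbit of $\rho$. In characteristic zero, that orbit is therefore dense and open in $\overline{\mathrm{GL}_r\cdot W}$. So it contains a $k_0$-point, a contradiction. ∎

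Fix $\partial$. Apply the ring homomorphism $\exp(t\partial)\colon k\to k[[t]]$ to the entries of $\rho$, and extend $k$-linearly to get $\rho(t)\colon\Lambda\to M_r(k[[t]])$. Let $N_n$ be the space $(k[s]/(s^n))^r$, with $\Lambda$ acting through $\rho(s)$.

**(2.3) Lemma.** *Suppose there is an integer $b$ such that every $N_n$ is a direct sum of modules defined over $k_0$ and modules of dimension at most $b$. Then $\partial\rho$ is inner.*

**Proof.** For a $\Lambda$-module $T$, let $Q(T)$ be the cokernel of
$$\operatorname{Hom}_k(T,k^r)[[t]]\longrightarrow\operatorname{Hom}_k(\Lambda\otimes_kT,k^r)[[t]],\qquad f\longmapsto\bigl(\lambda\otimes v\mapsto\rho(t)(\lambda)f(v)-f(\lambda v)\bigr).$$
It is a finitely generated $k[[t]]$-module, additive in $T$.

If $T$ is defined over $k_0$, the matrix of this map is obtained from a matrix over $k$ by applying $\exp(t\partial)$. Hence $Q(T)$ is free.

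If $\dim T\le b$, the matrix has bounded size, and its entries lie in the $k$-span of $1$ and the entries of $\rho(t)$. All its minors thus lie in one finite-dimensional subspace of $k[[t]]$, independent of $T$. The non-zero elements of this subspace have bounded order, so the torsion of $Q(T)$ has bounded length.

It follows that a single power $t^a$ annihilates the torsion of every $Q(N_n)$.

Now let $\mathbf Q$ be the cokernel of
$$M_r(k[[s,t]])\longrightarrow\operatorname{Hom}_k\bigl(\Lambda,M_r(k[[s,t]])\bigr),\qquad f\longmapsto\rho(t)f-f\rho(s).$$
The $k$-dual of $k[s]/(s^n)$ is free of rank one over that ring, so $Q(N_n)\cong\mathbf Q/s^n\mathbf Q$. Consider the class
$$\theta=\left[\frac{\rho(t)-\rho(s)}{t-s}\right]\in\mathbf Q.$$
Taking $f=1$ gives $(t-s)\theta=0$. The image of $\theta$ in $\mathbf Q/s^n\mathbf Q$ is therefore killed by $t^n$, and hence by $t^a$. As this holds for all $n$, Krull's intersection theorem gives $t^a\theta=0$.

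The module $\mathbf Q/(s-t)\mathbf Q$ is free over $k[[t]]$, since it too arises by base change along $\exp(t\partial)$. So $\theta$ vanishes there. Setting $t=0$ shows that $\rho'(0)=\partial\rho$ is inner. ∎

**(2.4) Theorem.** *If $R$ is not discrete, then for infinitely many $n$ there are $|k|$ pairwise non-isomorphic indecomposable MCM modules of multiplicity $n$.*

**Proof.** Call an MCM module *constant* if all its truncations are defined over $k_0$. By (2.2), a non-constant indecomposable module has $|k|$ non-isomorphic conjugates. They are indecomposable MCM modules of the same multiplicity. It thus suffices to show that the non-constant indecomposables have unbounded multiplicities.

Suppose these multiplicities are bounded. Then so are the numbers of generators. Since $R$ is not discrete, some MCM module $M=\operatorname{Coker}\varphi$ has a truncation $N=M/\mathfrak m^\ell M$ that is not defined over $k_0$. Choose $\partial$ as in (2.2).

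Let $M_n$ be the cokernel of $\exp(s\partial)\varphi$ over $R[s]/(s^n)$. The map $\exp(s\partial)$ is an automorphism of this ring that fixes $s$ and is the identity modulo $s$. Hence $M_n$ is filtered by $n$ copies of $M$, and so it is an MCM $R$-module. Moreover, $M_n/\mathfrak m^\ell M_n\cong N_n$. Decomposing the modules $M_n$ into indecomposables verifies the hypothesis of (2.3). This contradicts the choice of $\partial$. ∎

## 3. Discrete rings have minimal multiplicity

Set $G=\operatorname{gr}_{\mathfrak m}R$. Let $Y$ be the blow-up of $\operatorname{Spec}R$ at $\mathfrak m$, with exceptional divisor $Z=\operatorname{Proj}G$. We apply (1.5) to modules on curve sections of $R$.

**(3.1)** Assume that $R$ is singular and $d\ge2$, and set $g=d-1$. Let $\boldsymbol x=x_1,\dots,x_g$ and $y$ be elements of $\mathfrak m$ whose classes in $G_1$ form a system of parameters of $G$. Assume that $Z$ is Cohen–Macaulay at the finitely many points where $\boldsymbol x$ vanishes. A general choice has these properties.

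Let $O$ be the semilocal ring of $Y$ at those points. Then $\mathfrak mO=yO$, and $y$ together with the elements $u_i=x_i/y$ is a regular sequence in $O$. Set
$$C=R/(\boldsymbol x)\qquad\text{and}\qquad B=O/(\boldsymbol u).$$
Both rings are Cohen–Macaulay of dimension one, and $y$ has colength $e$ in both. Since $R$ is complete, $B$ is finite over $C$. The map $C_y\to B_y$ is a localization of an artinian ring, hence surjective. Comparing multiplicities shows that $C\subseteq B$ is a birational extension.

**(3.2) Lemma.** *In (3.1), assume that $x_1$ is generic.*

(a) *One has $\mathfrak mC=yB$. In particular, $\mathfrak m^2\subseteq(\boldsymbol x,y)$.*

(b) *If $\mathfrak n$ is a maximal ideal of $O$ and $\boldsymbol u$ is linearly independent modulo $\mathfrak n^2$, then $B_{\mathfrak n}$ is regular.*

**Proof.** Let $B'$ be any finite birational extension of $B$. Let $J\subseteq\mathfrak m$ be the preimage of the conductor $(C:B')$, and set $\mathfrak b=y^{-1}JO$. This ideal of $O$ contains $\boldsymbol u$. We first show that the natural map
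$$\operatorname{Tor}^O_g(B,B)\longrightarrow\operatorname{Tor}^O_g(O/\mathfrak b,B')\tag{$*$}$$
is zero.

Let $K$ be the Koszul complex on $\boldsymbol x$. Let $\kappa\in\operatorname{Tor}^R_g(R/J,B')$ be the image of the generator of $\operatorname{Tor}^R_g(C,C)\cong C$. We claim that $y\kappa=0$.

Take a minimal free resolution $(F,\delta)$ of $B'$ and lift $C\to B'$ to $K\to F$. The image $z\in F_g$ of the generator of $K_g$ represents $\kappa$. By (1.5) and (1.2) there is a map $h\colon F_g\to F_{g+1}$ with $(y-\delta h)\delta=0$. The components of $y-\delta h$ are thus cocycles $F_g\to R$. Evaluation of cocycles at $z$ gives the map
$$\operatorname{Hom}_C(B',C)\cong\operatorname{Ext}^g_R(B',R)\longrightarrow\operatorname{Ext}^g_R(C,R)\cong C,$$
whose image is the conductor. Hence $yz-\delta hz\in JF_g$, which proves the claim.

Now compute $\kappa$ from a minimal free resolution $P$ of $R/J$. It is represented by the image $z'\in P_g$ of the generator of $K_g$ under a lifting $K\to P$. The differential of $P\otimes_RO$ is divisible by $y$. Dividing it by $y$, as in the décalage construction, yields a complex $P'$ of free $O$-modules with $H_0(P')=O/\mathfrak b$. The map $K\to P$ induces a morphism from the Koszul complex on $\boldsymbol u$ to $P'$.

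Since $y\kappa=0$ and $y$ is $B'$-regular, $z'$ is a boundary in $P'\otimes_OB'$. Mapping $P'$ to a free resolution of $O/\mathfrak b$ shows that $(*)$ kills the generator of its source. So $(*)$ is zero.

(a) For $B'=B$, the map $(*)$ is the projection $B\to O/\mathfrak b$. Thus $\mathfrak b=O$, and the conductor equals $yB$. This gives $yB\subseteq\mathfrak mC\subseteq yB$, and then $\mathfrak m^2C=y\mathfrak mC$.

(b) Suppose $B_{\mathfrak n}$ is singular, and take $B'=(\mathfrak nB:\mathfrak nB)$. Then $(B:B')\subseteq\mathfrak nB$. By (a), $y^{-1}(C:B')$ is an ideal of $B'$ contained in $B$, so $\mathfrak b\subseteq\mathfrak n$. Map $B'$ onto $k$ at a maximal ideal over $\mathfrak n$. The vanishing of $(*)$ now says that the product of the classes of $u_1,\dots,u_g$ is zero in $\operatorname{Tor}^{O_{\mathfrak n}}(k,k)$. But the exterior algebra on $\mathfrak n/\mathfrak n^2$ embeds in that algebra [20, Ch. IV, App. I]. ∎

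**(3.3) Theorem.** *If $R$ is discrete and $d\ge2$, then $e=\operatorname{edim}R-d+1$.*

**Proof.** We may assume $R$ is singular. By (1.4), the elements in (3.1) can be chosen with $x_1$ generic. The ring $R/(\boldsymbol x,y)$ has length $e$ and embedding dimension $\operatorname{edim}R-d$. Its maximal ideal has square zero by (3.2)(a). ∎

**(3.4) Minimal multiplicity.** We record some standard consequences for a singular ring of minimal multiplicity. Set $c=e-1$, and let $\mathfrak q$ be a minimal reduction of $\mathfrak m$. Then $\mathfrak m^2=\mathfrak q\mathfrak m$ and $\mu(\omega)=c$. The Poincaré series of $k$ is $(1+t)^d/(1-ct)$.

For an MCM module $M$, the quotient of $\operatorname{gr}M$ by the initial forms of $\mathfrak q$ has length $e(M)$. So $\operatorname{gr}M$ is MCM over $G$, with Hilbert series
$$\frac{\mu(M)+(e(M)-\mu(M))t}{(1-t)^d}.$$
In particular, $G$ is Cohen–Macaulay. Formation of $\operatorname{gr}M$ commutes with reduction modulo an element whose class in $G_1$ is $G$-regular.

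The module $M$ is *Ulrich* if $\mu(M)=e(M)$, that is, if $\mathfrak mM=\mathfrak qM$. The first syzygy of any MCM module is Ulrich. If $M$ is Ulrich, then $\operatorname{gr}M$ has linear relations, so it is determined by $M/\mathfrak m^2M$. Moreover, every map $M\to\omega$ has image in $\mathfrak m\omega$, because modulo $\mathfrak q$ it lands in the socle.

## 4. Tangent cones in dimension at least three

In this section $R$ is discrete, $d\ge3$, and $R$ is not a hypersurface. By (3.3) it has minimal multiplicity $e\ge3$. We prove that it is one of the two cones in Theorem B.

**(4.1)** Let $\mathcal L$ be the sheaf on $Z$ associated to $\operatorname{gr}\omega$. It is globally generated. Let $x$ be any generic element whose class in $G_1$ is $G$-regular. Set $S=R/(x)$, and let $X\subset Z$ be the corresponding hyperplane section. It is connected and Cohen–Macaulay of dimension $s=d-2$. Write $H=\mathcal O(1)$.

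**(4.2) Proposition.** *The restriction $\mathcal L_X$ is invertible. The sheaf $\mathcal N=\mathcal L_X^{-1}(1)$ is globally generated and ample, and $\mathcal N\cdot H^{s-1}=2$. Moreover, $d\le4$, and if $d=4$ then $X$ is the Veronese surface.*

**Proof.** Apply (1.6) with $M=R$ and take canonical duals over $S$. For every $y\in\mathfrak m$, multiplication by $y$ on $\omega_S$ then factors through a free module $S^n$. As $\omega_S$ has no free summand, the first map lands in $\mathfrak mS^n$. Passing to associated graded modules gives a factorization
$$\mathcal L_X\longrightarrow\mathcal O_X(1)^n\longrightarrow\mathcal L_X(1)$$
of multiplication by the linear form $y$. Letting $y$ vary shows that $\mathcal L_X$ is locally free and $\mathcal L_X^\vee(1)$ is globally generated. The rank is one because $e(\omega)=e$.

Next let $W=\Omega^{d+1}k$. It is an Ulrich module, say of rank $r$. Let $\mathcal W$ be the sheaf of $\operatorname{gr}W$. Multiplication by any $y\in\mathfrak m$ is null-homotopic on the minimal resolution of $k$. Hence the linear part of that resolution gives a locally split exact complex on $Z$, whose terms are sums of powers of $H$. A twist of one of its cokernels is a rank $r$ bundle that surjects onto $\mathcal W$. The multiplicities agree, so the surjection is an isomorphism. Thus $\mathcal W$ is locally free and $\det\mathcal W=\mathcal O(a)$ for some $a$.

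By (1.6), multiplication by $y$ on $W/xW$ factors through $\omega_S^n$. The first map lands in $\mathfrak m\omega_S^n$ by (3.4). We obtain maps $\mathcal L_X^n\to\mathcal W_X$ that are surjective where $y\ne0$. So $\mathcal W_X\otimes\mathcal L_X^{-1}$ is globally generated.

Riemann–Roch on a curve section, with the Hilbert series in (3.4), gives
$$\mathcal L_X\cdot H^{s-1}=e-2\qquad\text{and}\qquad ae=r(e-1).$$
The first equality yields $\mathcal N\cdot H^{s-1}=2$. By the second, the determinant of $\mathcal W_X\otimes\mathcal L_X^{-1}$ has class $r(\mathcal N-H/e)$. This class is nef, so $\mathcal N$ is ample and
$$e^{s-1}\,\mathcal L_X\cdot\mathcal N^{s-1}\ge\mathcal L_X\cdot H^{s-1}=e-2>0.$$
Expanding $H=\mathcal L_X+\mathcal N$ now gives
$$2=\mathcal N\cdot H^{s-1}\ \ge\ \mathcal N^s+(s-1)\,\mathcal L_X\cdot\mathcal N^{s-1}\ \ge\ s.$$
Thus $d\le4$.

If $s=2$, then $\mathcal N^2=1$. Three general sections of $\mathcal N$ define a finite map $X\to\mathbb P^2$ of degree one. It is flat because $X$ is Cohen–Macaulay, so it is an isomorphism. Finally, $\mathcal N\cdot H=2$ gives $H=\mathcal O_{\mathbb P^2}(2)$. ∎

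**(4.3) Rigidity.** Let $A$ be the homogeneous coordinate ring of a surface $T$ that is either the Veronese surface or the smooth cubic scroll. Since $A$ has depth three, the degree $j$ part of the deformation space $T^1(A)$ embeds in $H^1(T,\Theta_T(j))$, where $\Theta_T$ is the tangent sheaf [18]. This group vanishes for $j>0$ by Bott vanishing on toric surfaces. For the Veronese surface it vanishes for all $j$.

Consequently, a complete local $k$-algebra with associated graded ring $A$ is isomorphic to $\widehat A$. Indeed, choose equations whose initial forms define $A$. Their lowest remaining terms give a class in $T^1(A)_j$ for some $j>0$, so they can be removed by changing coordinates and generators. These changes converge.

**(4.4) Proposition.** *One has $d=3$.*

**Proof.** Suppose $d=4$, and let $V$ be the Veronese ring. By (4.2) and (4.3), $S\cong\widehat V$. Since $T^1(V)=0$, the ring $R$ is the completion of $V[t]$.

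Let $\Theta$ be the tangent bundle of $\mathbb P^2$, with twists taken by $\mathcal O_{\mathbb P^2}(1)$. The $V$-module $N=\bigoplus_jH^0(\Theta(2j))$ is Ulrich, and its endomorphisms of degree zero are scalars. Moreover,
$$\operatorname{Ext}^1_V(N,N)_{-1}\cong H^1\bigl(\mathbb P^2,\mathcal End(\Theta)(-2)\bigr)\cong k^3.$$
For $v\neq0$ in this space, let $E_v$ be the graded self-extension of $N[t]$ with class $tv$. It is Ulrich, and the extension is non-split.

Given a graded isomorphism $E_v\cong E_w$, the composite $N[t]\to E_v\cong E_w\to N[t]$ is a scalar. It is zero, since otherwise $E_w$ would split. So the isomorphism respects the extensions, and $v$ and $w$ are proportional. The completions of the modules $E_v$ therefore have uncountably many associated graded modules. By (3.4), this contradicts discreteness. ∎

**(4.5) Lemma.** *The surface $Z$ is reduced and has at most two components.*

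**Proof.** By a dimension count, we may choose $x$ so that its hyperplane contains no embedded Zariski tangent space of $Z$. Let $Y'\subset Y$ be the zero scheme of $x$, viewed as a section of $\mathcal O_Y(1)$.

For a closed point $p\in X$, take $x_1=x$ and a general $x_2$ vanishing at $p$. Then $u_1,u_2$ are independent in the cotangent space of $Y$ at $p$. By (3.2)(b), the Cartier divisor $u_2=0$ on $Y'$ is regular at $p$. Thus $Y'$ is a regular surface along $X$.

The curve $X$ carries a globally generated ample line bundle of degree two. So either $X$ is reduced with at most two components, or $X=2E$ on $Y'$ with $E\cong\mathbb P^1$. In the second case $\mathcal O_E(-E)$ has positive degree, because $\mathcal O_{Y'}(-X)=\mathcal O_{Y'}(1)$. Then
$$\chi(\mathcal O_X)=\chi(\mathcal O_E)+\chi(\mathcal O_E(-E))\ge3,$$
whereas (3.4) gives $\chi(\mathcal O_X)=1$. The first case therefore holds, and the claim for the Cohen–Macaulay scheme $Z$ follows. ∎

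The next lemma uses Serre's construction of rank two modules.

**(4.6) Lemma.** *Each component $Z'$ of $Z$ has a dense subset in which any two points lie on an integral curve in $Z'$ of degree at most two. If $Z'\ne Z$, the curve can be taken to be a line.*

**Proof.** Let $p\in Z'$ be a smooth point of $Z$. A regular curve in $Y$ transversal to $Z$ at $p$ gives a prime $\mathfrak p$ such that $R/\mathfrak p$ is a discrete valuation ring with tangent direction $p$. A generator of $\operatorname{Ext}^1_R(\mathfrak p,\omega)\cong R/\mathfrak p$ defines an exact sequence
$$0\to\omega\to M_p\to\mathfrak p\to0.$$
Here $\operatorname{Ext}^{>0}_R(M_p,\omega)=0$, so $M_p$ is MCM.

The Poincaré series of $R/\mathfrak p$ is $(1+t)^2/(1-ct)$. Hence $\mu(\mathfrak p)=c+2$, and $\Omega^1\mathfrak p$ has multiplicity $e^2$ and $e^2$ generators. It is thus Ulrich, so the map $\Omega^1\mathfrak p\to\omega$ that defines the extension lands in $\mathfrak m\omega$. Therefore $\mu(M_p)=2e$, and $M_p$ is Ulrich.

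The module $\operatorname{gr}\mathfrak p$ is the homogeneous ideal of $p$, shifted by one. The Hilbert series of $\operatorname{gr}\omega$, $\operatorname{gr}M_p$, and $\operatorname{gr}\mathfrak p$ have numerators $c+t$, $2e$, and $c+2-t$. These are additive, which forces $\omega\cap\mathfrak m^jM_p=\mathfrak m^j\omega$ for all $j$. The associated graded sequence is therefore exact.

By discreteness and (3.4), the modules $\operatorname{gr}M_p$ are isomorphic for all $p$ in some dense set $\Sigma$. So there is a single sheaf $\mathcal E$ with exact sequences
$$0\to\mathcal L\xrightarrow{\ \sigma_p\ }\mathcal E\to\mathcal I_p(1)\to0\qquad(p\in\Sigma).$$

Take distinct $p,q\in\Sigma$, and let $f\colon\mathcal L\to\mathcal I_q(1)$ be the composite of $\sigma_p$ with $\mathcal E\to\mathcal I_q(1)$. Its cokernel is a quotient of $\mathcal I_p(1)$. If $f$ vanished generically on $Z'$, then $\mathcal I_q$ would be a quotient of $\mathcal I_p$ near $q$, hence principal there. This is impossible.

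The sheaf $\mathcal L$ is invertible at smooth points of $Z$, being maximal Cohen–Macaulay of rank one. Thus $f$, as a map to $\mathcal O(1)$, vanishes along an integral curve $D\subset Z'$ through $q$. The ideal of $q$ in $D$ is then a quotient of $\mathcal I_p$. If $p\notin D$, it would be a quotient of $\mathcal O_D$, although it has no non-zero global section. Hence $p\in D$.

Choose $x$ in (4.1) anew, general with respect to $D$ and $f$. Then $f$ restricts to a section of $\mathcal N$ that is non-zero on each component of $X\cap Z'$ and vanishes at the $\deg D$ points of $X\cap D$. So $\deg D\le\deg\mathcal N|_{X\cap Z'}$. By (4.2), this is at most two, and at most one if $Z'\ne Z$. ∎

**(4.7) Theorem.** *The ring $R$ is the completed cone over the Veronese surface or over the smooth cubic scroll.*

**Proof.** If $Z$ had two components, both would be planes by (4.6), giving $e=2$. So $Z$ is an integral surface of minimal degree. By del Pezzo's theorem [7], it is the Veronese surface or a scroll $S(a,b)$ with $0\le a\le b$ and $a+b=e$.

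Let $F$ be the fiber class on the ruled surface that maps onto $S(a,b)$. An integral curve other than the negative section has class $\alpha(H-aF)+\beta F$ with $\alpha,\beta\ge0$, and degree $\alpha b+\beta$. A curve joining two general points has $\alpha\ge1$. Since $e\ge3$, Lemma (4.6) forces $b=2$, $\alpha=1$, and $\beta=0$. On $S(2,2)$ these curves are the fibers of the second ruling, and they do not join two general points. Only $S(1,2)$ remains. Now apply (4.3). ∎

## 5. Surfaces

We describe modules on a non-normal surface by gluing modules on its normalization, following Burban and Drozd [4]. The case of $P_n$ in the next result is among their examples; we include a short proof.

**(5.1) Proposition.** *For every finite group $\Gamma$ of $k$-automorphisms of $P_n$, the ring $P_n^\Gamma$ is Cohen–Macaulay of countable and bounded CM type.*

**Proof.** Set $A_i=k[[x_{i-1},x_i]]$. For $i\le j$ and integers $a_i,\dots,a_{j-1}$, call
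$$\{(f_i,\dots,f_j)\in A_i\times\dots\times A_j : f_{l+1}=x_l^{a_l}f_l\text{ on the $x_l$-axis for }i\le l<j\}$$
a *string*. We show by induction on $n$ that every MCM $P_n$-module is a direct sum of strings. For $n=1$ the modules are free.

Consider two strings ending at $A_n$. There is always a homomorphism between them that is multiplication by $x_n$ on $A_n$ and zero elsewhere. In at least one direction there is also one that is the identity on $A_n$. To construct it, move leftward, using the identity while the exponents agree. If one string stops, project onto it. If instead $a_l>a_l'$ at the first disagreement, use $x_l^{a_l-a_l'}$ on $A_l$ and zero further left.

Let $M$ be MCM over $P_{n+1}$. Let $M'$ and $M''$ be the $S_2$-hulls of its restrictions to $P_n$ and $A_{n+1}$, and set $K=k((x_n))$. The ring has a node at the generic point of the $x_n$-axis. So $M$ is the fiber product of $M'$ and $M''$ over a common quotient $W$ of the vector spaces $M'\otimes K$ and $M''\otimes K$.

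By induction and the previous paragraph, $\operatorname{End}M'$ acts on $M'\otimes K$ as the full stabilizer of a chain of $k[[x_n]]$-lattices. The same holds for the free module $M''$. Any two lattice chains in $W$ have a common adapted basis, by the affine Bruhat decomposition. Such a basis lifts to each of the two spaces and is completed to an adapted basis by vectors in the kernel. Up to order and powers of $x_n$, these changes of basis are induced by automorphisms of $M'$ and $M''$. After applying them, $M$ is a direct sum of strings.

The ring $R=P_n^\Gamma$ is a direct summand of the finite $R$-module $P_n$, hence Cohen–Macaulay. Each MCM $R$-module $M$ is a summand of the $S_2$-hull of $P_n\otimes_RM$. By Krull–Schmidt, each indecomposable one is an $R$-summand of a string. ∎

**(5.2)** For the rest of the section, $R$ is discrete of dimension two. It is reduced by (1.5). Vector bundles on $U$ correspond to MCM modules that are locally free on $U$, so by (1.3) they are countable in number up to isomorphism.

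This countability passes to finite étale covers of $U$, since a bundle on the cover is a summand of the pullback of its direct image. It also passes to each component of the normalization $\widetilde U$. Indeed, a bundle of constant rank on $\widetilde U$ is trivial near the finitely many points over the singular points of $U$, and so it is a pullback.

Let $A$ be the normalization of $R$.

**(5.3) Lemma.** *Each local factor $A_i$ of $A$ has the form $k[[u,v]]^{\Gamma_i}$, where the finite group $\Gamma_i$ acts freely on the punctured spectrum.*

**Proof.** Numerically trivial line bundles on a resolution inject into the class group of $A_i$. For each effective exceptional divisor $D$, they surject onto $\operatorname{Pic}^0(D)$, a group of dimension $h^1(\mathcal O_D)$. As the class group is countable, $A_i$ is a rational singularity. Its class group is then finite [16, §17].

The canonical cover of $A_i$ is Gorenstein and étale over the punctured spectrum. By (5.2), the same argument shows that it is rational. It is thus regular or a Kleinian singularity, and the claim follows. ∎

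For a singular point $\mathfrak p$ of $U$, let $K=k((t))$ be its residue field. Write $\widetilde K=A_{\mathfrak p}/\operatorname{rad}A_{\mathfrak p}=\prod_jK_j$. We call the primes of $A$ over singular points of $U$ *branches*.

**(5.4) Lemma.** *The ring $R_{\mathfrak p}$ is the preimage of $K$ in $A_{\mathfrak p}$, and $\dim_K\widetilde K=2$.*

**Proof.** Let $R'\subseteq A$ be the intersection of the conditions $a\in R_{\mathfrak p}+\operatorname{rad}A_{\mathfrak p}$ over all singular points $\mathfrak p$. Suppose $R'_{\mathfrak p}\ne R_{\mathfrak p}$. By Nakayama's lemma there is a surjection of $R_{\mathfrak p}$-algebras
$$R'_{\mathfrak p}\to K[\varepsilon]/(\varepsilon^2),\qquad a\mapsto\bar a+D(a)\varepsilon.$$
The map $a\mapsto D(a)/\bar a$ is a homomorphism from $(R'_{\mathfrak p})^\times/R_{\mathfrak p}^\times$ onto the additive group $K$. It sends $(R')^\times$ to elements with bounded pole order, because $D(R')$ is a finite $R$-module. The cokernel of
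$$(R')^\times\longrightarrow\bigoplus_{\mathfrak p}(R'_{\mathfrak p})^\times/R_{\mathfrak p}^\times$$
is therefore uncountable. It embeds in $\operatorname{Pic}U$, a contradiction. This proves the first claim.

By Milnor patching, a bundle on $U$ is now a bundle on $\widetilde U$ together with a $K$-form of its fiber over each $\widetilde K$.

Suppose $\nu=\dim_K\widetilde K\ge3$. Let $\widetilde O$ be the integral closure of $O=k[[t]]$ in $\widetilde K$. Glue the trivial bundle of rank three along an arbitrary $K$-form, identified with $K^3$. The resulting bundle determines an $\widetilde O$-lattice in $\widetilde K^3$, spanned by $A^3$, up to $\mathrm{GL}_3(K)$. Every lattice occurs.

Consider the lattices
$$L=\widetilde Of_1+t\widetilde Of_2+t^2\widetilde Of_3,$$
where $f_1,f_2,f_3$ is a basis of $\widetilde O^3$ and the coordinates of $f_1$ are $k$-linearly independent in $\widetilde O/t\widetilde O$. The smallest $O$-lattice in $K^3$ whose $\widetilde O$-span contains $L$ is $O^3$. So an element of $\mathrm{GL}_3(K)$ that relates two such lattices lies in $\mathrm{GL}_3(O)$. It then relates the flags spanned by their bases in $(\widetilde O/t\widetilde O)^3$.

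These flags form a variety of dimension $3\nu>8=\dim\mathrm{PGL}_3$. We obtain uncountably many bundles, contrary to (5.2). ∎

Each singular point of $U$ is thus a *node*, with $\widetilde K=K\times K$, or a *pinch*, with $\widetilde K$ a quadratic field extension. Let $\Delta_i\subset\operatorname{Spec}k[[u,v]]$ be the reduced preimage of the branches on $A_i$.

**(5.5) Lemma.** *The curve $\Delta_i$ is empty, smooth, or a union of two smooth transversal curves.*

**Proof.** Suppose not, and set $T=k[[u,v]]$. For each component $b$ of $\Delta_i$, let $(O_b,\mathfrak n_b)$ be its normalization. Consider free $T$-modules $F$ equipped, for every $b$, with a filtration of $F\otimes O_b/\mathfrak n_b^2$ by direct summands in nine steps. They form a Krull–Schmidt category $\mathcal C$.

*Step 1. There are uncountably many non-isomorphic objects $\xi$ with $F=T^9$ and full flags.*

If $\Delta_i$ has at least three components, this holds because triples of flags in $k^9$ form a variety of dimension greater than $81$.

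Otherwise, one component is singular or two smooth components are tangent. For a singular component, $T\to O_b/\mathfrak n_b^2$ factors through $k$, and a flag is a tangent vector to the flag variety. For tangent components, the two quotients $O_b/\mathfrak n_b^2$ of $T$ coincide, and two flags that agree modulo $\mathfrak n_b$ differ by a tangent vector. In both cases it suffices to show that a Borel subgroup of $\mathrm{GL}_9$ has infinitely many orbits on $\mathfrak{gl}_9/\mathfrak b$.

We use a familiar dimension count; cf. [17]. Divide the matrices into blocks of size three. The two blocks just below the diagonal form a subquotient of dimension $18$. The Borel subgroup acts on it through its three diagonal blocks modulo scalars, a group of dimension $17$.

*Step 2. Descent to $A_i$.*

Lift the flags of $\xi$ to the rings $O_b$, and form $\bigoplus_{\gamma\in\Gamma_i}\gamma^*\xi$. By Galois descent we get a reflexive $A_i$-module $E$ of rank $r=9|\Gamma_i|$, independent of $\xi$, with a filtration of $E\otimes K_j$ at each branch $j$. Refine these filtrations to full flags. On the other factors of $A$, take free modules of rank $r$ with arbitrary flags.

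At each branch $j$, let $L_j$ be the lattice spanned by the module over the valuation ring of $K_j$. Choose a basis $e_{j,1},\dots,e_{j,r}$ of $L_j$ whose final segments span the flag. For $b$ over $j$, the lattices $L_j\otimes O_b$ and $\bigoplus_\gamma\gamma^*F\otimes O_b$ are commensurable and independent of $\xi$. So for some fixed $N$, the flags modulo $t^NL_j$ determine the filtrations modulo $\mathfrak n_b^2$.

*Step 3. Gluing.*

At a node, let $j'$ be the branch paired with $j$. At a pinch, set $j'=j$ and use the Galois involution of $K_j$. Define semilinear maps by
$$\phi_j(e_{j,l})=t^{N(2l-r-1)}e_{j',r+1-l}.$$
Since $\phi_{j'}\phi_j=1$, they define $K$-forms, and hence a bundle on $U$.

This bundle determines $E$ together with the lattices $\phi_{j'}(L_{j'})$, up to automorphisms of $E$. Modulo $t^NL_j$, the intersection
$$L_j\cap t^{N(2l-r-1)}\phi_{j'}(L_{j'})$$
is the span of $e_{j,l},\dots,e_{j,r}$. So the bundle determines $\bigoplus_\gamma\gamma^*\xi$ in $\mathcal C$. By Krull–Schmidt it determines $\xi$ up to finitely many choices. Step 1 now contradicts (5.2). ∎

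**(5.6) Theorem.** *There are an integer $n$ and a finite group $\Gamma$ with $R\cong P_n^\Gamma$.*

**Proof.** If $R$ is normal, this is (5.3). Otherwise every $\Delta_i$ is non-empty, because $U$ is connected. By (5.5), we can choose coordinates in which $\Gamma_i$ is linear and $\Delta_i\subseteq\{uv=0\}$. The group is either diagonal, or it interchanges the two components of $\Delta_i$ and has a diagonal subgroup of index two. In the latter case we call $A_i$ *folded*.

Form the graph with a vertex for each $A_i$, an edge for each node, and a half-edge for each pinch and each fold. It is connected, with valences at most two. It cannot be a cycle: multiplying the leading coefficients of gluing parameters around the cycle would give an invariant in $k^\times$ that distinguishes uncountably many line bundles. So it is a path with at most two half-edges.

If there is a half-edge, construct an étale double cover $U^\sharp\to U$ by patching the following covers.

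- Over nodes and unfolded components, take the trivial cover.
- Over a folded component, take the cover given by the diagonal subgroup.
- Over a pinch, take the extension $\widetilde K/K$.

These are compatible, since all of them split over the branch fields $K_j$. The cover has no pinches or folds, and its graph is the double of the path along the half-edges. Two half-edges would give a cycle, which is excluded by (5.2).

Thus $R$ is either a ring $R^\sharp$ whose graph is a path without half-edges, or the invariant ring of an involution $\iota$ that reverses such a path.

Write the components of $R^\sharp$ in order as $k[[u_i,v_i]]^{C_i}$ for $1\le i\le n$. Each $C_i$ is diagonal and acts faithfully on both axes; let $m_i$ be its order. Rescale each coordinate by a unit that is a series in its $m_i$th power, so that the gluing identifies $v_i^{m_i}$ with $u_{i+1}^{m_{i+1}}$. If $\iota$ is present, work symmetrically outward from the middle, choosing an eigenvector as uniformizer on a middle axis. Then $\iota$ takes monomials to scalar multiples of monomials.

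Let $N$ be a common multiple of the $m_i$. Embed $R^\sharp$ in $P_n$ by
$$u_i=x_{i-1}^{N/m_i},\qquad v_i=x_i^{N/m_i}.$$
The exponents on the $i$th plane generate a lattice $\Lambda_i$ that meets both axes in $N\mathbb Z$. Since the planes form a chain, $\Lambda=\sum\Lambda_i\subseteq\mathbb Z^{n+1}$ is the amalgam of these lattices and meets the $i$th plane in $\Lambda_i$. So $R^\sharp$ is the invariant ring of the finite diagonal group $\Gamma_0=\operatorname{Hom}(\mathbb Z^{n+1}/\Lambda,k^\times)$.

Finally, $\iota$ is the reversal $x_i\mapsto x_{n-i}$ followed by a character of $\Lambda$. Extend the character to $\mathbb Z^{n+1}$. This lifts $\iota$ to an automorphism of $P_n$ that normalizes $\Gamma_0$ and has its square in $\Gamma_0$. Together they generate the required group. ∎

## 6. On the number of maximal Cohen–Macaulay modules

We now prove Theorems A and B. The cases not yet treated reduce to known results.

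**(6.1) Dimension at most one.** An artinian ring that is not a principal ideal ring has $|k|$ non-isomorphic indecomposable modules [15, §2].

Let $d=1$. By Greuel and Knörrer [10] and by Leuschke and Wiegand [15, Thm. 2.4], the rings of bounded CM type are exactly those listed in Theorem B. The reduced ones have finite CM type, and the two non-reduced hypersurfaces have countable CM type [3]. The remaining ring is a finite birational extension of $k[[x,y]]/(xy^2)$, so it has countable CM type too. Every other ring has $|k|$ non-isomorphic indecomposable MCM modules that are locally free on $U$ [15, Thm. 2.5].

By (1.3), a discrete ring of dimension at most one therefore appears in Theorem B.

**(6.2) Hypersurfaces.** Let $R$ be a discrete singular hypersurface with $d\ge2$. It is reduced of multiplicity two by (1.5) and (3.3). So it has an equation $z^2+f$ with $f\ne0$ not involving $z$.

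By Knörrer [14], an MCM $R/(z)$-module $N$ without free summands is a summand of $\Omega^1_RN/z\Omega^1_RN$. Hence $R/(z)$ is discrete. Descending to dimension one and applying (6.1) shows that $R$ is simple or of type $A_\infty$ or $D_\infty$. Conversely, these rings have countable and bounded CM type; see [3, 14] and [15, Thm. 3.1].

The next result contains Theorem B and the dichotomy in Theorem A.

**(6.3) Theorem.** *The following conditions are equivalent.*

(i) *$R$ is discrete.*

(ii) *$R$ is one of the rings listed in Theorem B.*

(iii) *$R$ has countable CM type.*

(iv) *$R$ has bounded CM type.*

*If they fail, then for infinitely many $n$ there are $|k|$ pairwise non-isomorphic indecomposable MCM modules of multiplicity $n$.*

**Proof.** Condition (i) implies (ii) by (6.1) for $d\le1$, by (5.6) for $d=2$, and by (6.2) and (4.7) for $d\ge3$. Condition (ii) implies (iii) and (iv) by (6.1), (5.1), and (6.2), together with the fact that the two exceptional cones have finite CM type [1]. Clearly (iii) implies (i). Theorem (2.4) shows that (iv) implies (i), and it gives the final assertion. ∎

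The last claim of Theorem A answers the question of Huneke and Leuschke.

**(6.4) Corollary.** *If $R$ is an isolated singularity of countable CM type, then it has finite CM type.*

**Proof.** By (6.3), $R$ has bounded CM type. By a theorem of Dieterich and Yoshino, a complete equicharacteristic Cohen–Macaulay isolated singularity with perfect residue field and bounded CM type has finite CM type; see [15, Thm. 4.5]. ∎

For the rings considered here, [5, Cor. (4.4)] extends from finite to countable CM type.

**(6.5) Corollary.** *If $R$ has countable or bounded CM type, then $R$ is a hypersurface or every totally reflexive $R$-module is free.*

**Proof.** Assume $R$ is not a hypersurface. It has minimal multiplicity by (3.3) if $d\ge2$. If $d=1$, the same holds because the listed rings have $e\le3$. Thus $R$ is Golod and not a hypersurface, and over such rings totally reflexive modules are free [2]. ∎

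**(6.6) Questions.** Characteristic zero was used in Section 2 and in taking covers and invariants in Section 5. Does the dichotomy in Theorem A hold in positive and mixed characteristic? The proof of (2.4) does not use that the ring $R$ is Cohen–Macaulay. Does countable CM type imply bounded CM type without that hypothesis?
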